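\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Main theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Si}{S^2_{\infty}(\mathbb{H}^3)}
\newcommand{\PI}{\partial_{\infty}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Uncountably many least area planes]{Uncountably many least area planes with the same smooth asymptotic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $C^2$ Jordan curve in $S^2_{\infty}(\mathbb{H}^3)$ is the asymptotic boundary of a complete embedded plane which minimizes area among surfaces of all topological types. For a set of such curves which is open and dense in the $C^0$ topology, none of these planes is proper, and there are uncountably many pairwise disjoint ones. In particular, a real analytic Jordan curve can bound uncountably many embedded least area planes.
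\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper concerns the planes which solve the asymptotic Plateau problem in $\BH^3$. The problem has two classical solutions. Anderson \cite{A1} spanned a curve in $\Si$ by a surface which minimizes area among all competitors. Such a surface may have positive genus \cite{A2}, and Mart\'in and White \cite{MW} realized every open orientable surface as an area minimizing surface in $\BH^3$. On the other hand, the work of Anderson \cite{A2}, Gabai \cite{Ga2} and Soma \cite{So} gives an embedded plane, which minimizes area only among disks. See also \cite[Section~3]{HLS}.

As for the number of solutions, Coskunuzer \cite{Co1} proved uniqueness of the least area plane for an open dense set of $C^3$ Jordan curves. He asked \cite[Section~5.3]{Co1} whether a smooth Jordan curve can bound infinitely many least area planes. In \cite{Co3} he obtained generic uniqueness for continuous curves, along with examples of nonuniqueness. Huang, Lowe and Seppi \cite{HLS} constructed a quasicircle bounding uncountably many stable minimal planes.

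The planes studied in \cite{Co1} extend to the closed disk, so they are proper, although the definition of a least area plane does not require this. In $\BR^3$ nothing would be lost, since complete embedded minimal planes are proper by a theorem of Colding and Minicozzi \cite{CM2}. Nonproper embedded minimal planes in $\BH^3$ were found in \cite{Co4,CMT}, but their asymptotic boundaries are not Jordan curves. The main theorem of \cite{Co2} asserts that an embedded least area plane is proper whenever its asymptotic boundary is a Jordan curve with a smooth point.

We show that a single surface can have the virtues of both classical solutions, and that in general this forces both properness and finiteness to fail. Throughout, \emph{embedded} means injectively immersed, as it does for the leaves of a lamination.

\begin{mainthm}
Let $A$ be the set of $C^2$ Jordan curves in $\Si$.
\begin{enumerate}
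\item For every $\Gamma\in A$ there is a complete embedded area minimizing plane $\Sigma$ in $\BH^3$ with $\PI\Sigma=\Gamma$.
\item If no such plane is proper, then there are uncountably many pairwise disjoint such planes.
\item The hypothesis of \textup{(2)} holds for all $\Gamma$ in a subset $A'\subset A$ which is open and dense in the $C^0$ topology.
\end{enumerate}
\end{mainthm}

The set $A'$ contains real analytic curves, and its $C^3$ members form an open set in the $C^3$ topology. So, with least area planes defined as in \cite{Co1}, the answer to Coskunuzer's question is yes, and generic uniqueness cannot be extended from proper planes to all complete embedded ones. It also follows that the assertion of \cite{Co2} is false for embedded planes in the above sense. We make no claim about the number of \emph{proper} least area planes.

The proof runs as follows. We consider laminations whose leaves are all calibrated by one bounded divergence free vector field. If a complementary region has nonzero first Betti number, we change the vector field in that region so that it calibrates a new complete leaf. Hence the complementary regions of a maximal lamination have no first homology, and an innermost disk argument finds a plane on the boundary of one of them. Finally, a study of holonomy shows that the closure of this plane contains a proper plane or uncountably many planes.

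Section~\ref{sec2} collects the background. In Section~\ref{sec3} we construct the maximal lamination, and in Section~\ref{sec4} we find the planes in it. Section~\ref{sec5} describes the set $A'$. Section~\ref{sec6} contains an application to closed manifolds and some questions.

\section{Preliminaries}\label{sec2}

Surfaces are smooth, immersed and oriented. We specify the orientation by a unit normal $\nu$. The asymptotic boundary $\PI\Sigma$ is the set of accumulation points of $\Sigma$ in $\Si$.

\begin{defn}
A surface, possibly disconnected, is \emph{area minimizing} if each compact subsurface has least mass among the compactly supported integral currents with the same boundary. A \emph{least area plane} is a plane whose compact subdisks minimize area among disks with the same boundary. Thus an area minimizing plane is a least area plane.
\end{defn}

We will use three classical results.

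\begin{thm}[Schoen \cite{Sc}]\label{schoen}
There is a universal bound for the second fundamental form of a complete, oriented, stable minimal surface in $\BH^3$.
\end{thm}

Such a surface has curvature at most $-1$, and injectivity radius bounded below by a universal positive constant. If it is connected, its exponential map at any point is a universal covering by $\BR^2$. For a sequence of such surfaces with convergent base points, a subsequence of the resulting maps $\BR^2\to\BH^3$ converges smoothly on compact sets to a complete minimal immersion. A closed set which is a disjoint union of embedded surfaces of this kind is a lamination; see \cite[Appendix~B]{CM1}.

\begin{thm}[see \cite{Gi} and {\cite[Section~37]{Sim}}]\label{regularity}
The support of an area minimizing integral $2$--current in a Riemannian $3$--manifold is a smooth minimal submanifold away from its boundary. In particular, a locally perimeter minimizing set can be taken open with smooth minimal boundary. For such sets $E\subset\BH^3$, both $E$ and its complement have volume at least a universal $c_0>0$ in each unit ball centered on $\partial E$. Every sequence $E_n$ of such sets has a subsequence converging in $L^1_{\rm loc}$ to another one, $E$.
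\end{thm}

By the volume bounds, a compact subset of the limit $E$ lies in $E_n$ for large $n$, and the same holds for the exteriors.

\begin{thm}[Omori \cite{Om}]\label{omori}
On a complete surface with curvature bounded below, a smooth function $f$ which is bounded above and satisfies $\Delta f=2f$ is nonpositive.
\end{thm}

We work in the upper half space $\{(z,h):z\in\BR^2,\ h>0\}$. On a minimal surface, the equation $\Delta f=2f$ holds for $f=1/h$, and for the hyperbolic sine of the signed distance to a geodesic plane.

Fix a regular $C^2$ Jordan curve $\Gamma\subset\BR^2$. Let $\Omega^+$ and $\Omega^-$ be its complementary domains in $\Si$, with $\Omega^+$ bounded in $\BR^2$. Let $C\subset\BH^3$ be the convex hull of $\Gamma$, and put $\rho=\dist(\cdot,C)$. Radial projection from a point of $C$ shows that $\BH^3\setminus C$ has two components $O^\pm$, both simply connected. The set $O^\pm$ is the union of the open half spaces whose closed ideal disks lie in $\Omega^\pm$. For $z$ near $\Gamma$, let $z'$ be the nearest point of $\Gamma$ and put $\Pi(z,h)=(z',h)$. The fibers of $\Pi$ are horizontal segments.

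\begin{lem}\label{collar}
There is $h_0>0$ such that the following hold for every nonempty complete area minimizing surface $L$ on which $\rho$ is bounded.
\begin{enumerate}
\item $L\subset C$, and every component of $L$ meets $\{h<h_0\}$.
\item $L\cap\{h<h_0\}$ is transverse to the fibers of $\Pi$, and $\Pi$ makes it a covering space of $\Gamma\times(0,h_0)$. Hence $\PI L=\Gamma$.
\item The normals of all sheets of this covering point to the same side of $\Gamma$.
\item If $L$ is connected and properly embedded, there is only one sheet.
\end{enumerate}
\end{lem}

\begin{proof}
Theorem~\ref{omori}, applied with each geodesic plane bounding a half space that contains $C$, gives $L\subset C$. Applied to $1/h$, it gives $\inf h=0$ on each component.

Choose $r>0$ so that the open disks of radius $r$ tangent to $\Gamma$ miss $\Gamma$. Let $(z,h)\in C$ with $h<r$, and let $s$ be the Euclidean distance from $z$ to $\Gamma$. The open half ball over a disk missing $\Gamma$ misses $C$. This gives first $s\le h$, and then $(r-s)^2+h^2\ge r^2$. Therefore
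\begin{equation}\label{thin}
s\le h^2/r .
\end{equation}
So in the hyperbolic unit ball about $(z,h)$, the hull lies within hyperbolic distance $O(h)$ of the vertical plane tangent to $\Gamma$ at $z'$. By Theorem~\ref{schoen}, the tangent planes of $L$ approach these vertical planes uniformly as $h\to0$. For small $h_0$, then, $\Pi$ is a local diffeomorphism of bounded distortion on $L\cap\{h<h_0\}$. By completeness it is a covering.

Suppose two sheets over a subarc of $\Gamma$ have opposite orientations. Their parts over a Euclidean disk of radius $h/2$ centered at height $h$ have area bounded below. But the two boundary curves cobound an annulus of area $O(h)$. For small $h$ this contradicts minimization, which proves (3). A connected properly embedded surface separates $\BH^3$, so consecutive sheets would have opposite orientations. This proves (4).
\end{proof}

\section{Maximal calibrated laminations}\label{sec3}

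The aim of this section is to construct an area minimizing lamination in $C$ whose complementary regions have no first homology.

\begin{defn}
A \emph{calibration} is a measurable vector field $X$ on $\BH^3$ with $|X|\le1$ and $\dv X=0$ as a distribution. Let $U$ be an open subset of $\BH^3$, or a covering space of one. The \emph{excess} of $v\in BV_{\rm loc}(U)$ is $e_X(v)=|Dv|-\dv(vX)$. That is,
\begin{equation}\label{excess}
\int\zeta\,de_X(v)=\int\zeta\,|Dv|+\int v\,\langle X,\nabla\zeta\rangle ,\qquad \zeta\in C_c^\infty(U).
\end{equation}
For a set $E$ we write $e_X(E)=e_X(\one_E)$. A surface is \emph{calibrated} by $X$ if each small piece of it bounds, in some open set, a set of zero excess into which $\nu$ points.
\end{defn}

The calibrations form a weak-$*$ compact metrizable subset of $L^\infty$. For smooth $v$ the excess has density $|\nabla v|-\langle X,\nabla v\rangle$. By approximation it is always a nonnegative measure; see \cite{An}. The coarea formula gives
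\begin{equation}\label{coarea}
e_X(v)=\int_{\BR}e_X(\{v>t\})\,dt .
\end{equation}

\begin{lem}\label{sets}
A set of zero excess is locally perimeter minimizing. If $X_n\to X$ weak-$*$ and $e_{X_n}(E_n)\to0$ on compact subsets of $U$, then a subsequence of $E_n$ converges in $L^1_{\rm loc}(U)$ to a set $E$ with $e_X(E)=0$.
\end{lem}

\begin{proof}
If $\zeta=1$ near the compact set where two sets differ, the last term of \eqref{excess} is the same for both. This proves the first statement. For the second, \eqref{excess} bounds the perimeters of the $E_n$ locally, so a subsequence converges. For $\zeta\ge0$, the first term on the right of \eqref{excess} is lower semicontinuous, and the second converges.
\end{proof}

\begin{lem}\label{surfaces}
A surface calibrated by $X$, connected or not, is area minimizing. Two disks calibrated by $X$ with a common interior point coincide near that point, with the same orientation.
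\end{lem}

\begin{proof}
Average $X$ over smooth probability measures on the isometry group which concentrate at the identity. We get smooth calibrations $X_\epsilon\to X$ in $L^1_{\rm loc}$. If $e_X(E)=0$, then
\[
\int_{\partial E}\zeta\langle X_\epsilon,\nu\rangle=-\int_E\langle X_\epsilon,\nabla\zeta\rangle\longrightarrow\int_{\partial E}\zeta .
\]
Since $\langle X_\epsilon,\nu\rangle\le1$, it tends to $1$ in $L^1_{\rm loc}$ on any calibrated surface. The flux of $X_\epsilon$ through a compact piece $K$ therefore tends to the area of $K$. This flux is the same for every current with boundary $\partial K$, and is at most the mass of that current. So $K$ minimizes.

Apply this to the sum of the two disks. By Theorem~\ref{regularity} they coincide near a common point. Their orientations agree, as cancellation would decrease the mass.
\end{proof}

Call a connected, complete, embedded surface in $C$ calibrated by $X$ an \emph{$X$--leaf}. By Lemmas~\ref{collar} and~\ref{surfaces}, a connected complete immersed surface which is calibrated by $X$ and has $\rho$ bounded covers an $X$--leaf. Distinct $X$--leaves are disjoint. By Theorem~\ref{schoen} and Lemma~\ref{sets}, the closure of a union of $X$--leaves is again a union of $X$--leaves, and $\nu$ is continuous on it.

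\begin{defn}
A \emph{calibrated lamination} $\Lambda$ is a closed union of oriented surfaces which are all $X$--leaves for some one calibration $X$. A \emph{gap} of $\Lambda$ is a component of $\BH^3\setminus\Lambda$.
\end{defn}

The next lemma is a form of the duality between mass and comass \cite{Fe}. We identify $1$--forms with vector fields.

\begin{lem}\label{duality}
Let $W$ be a gap of a calibrated lamination $\Lambda$, where $\Lambda$ may be empty. Let $\alpha$ be a smooth closed $1$--form on $W$ which vanishes where $\rho>1$. Then there are calibrations $X_n$ of $\Lambda$ and functions $u_n\in C_c^\infty(\BH^3)$ such that
\begin{enumerate}
\item $|\alpha+du_n|-\langle X_n,\alpha+du_n\rangle\to0$ in $L^1_{\rm loc}(W)$;
\item $u_n\to0$ and $du_n\to0$ in $L^1_{\rm loc}(W\cap\{\rho>2\})$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X_0$ calibrate $\Lambda$. Exhaust $W$ by relatively compact open sets $W_n$, and put $U_n=W_n\cup(W\cap\{\rho>1\})$. Then $\alpha\in L^1(U_n)$, and $U_n$ has positive distance from $\Lambda$. On integrable $1$--forms on $U_n$ consider the sublinear functional
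\[
p(\xi)=\int_{U_n}|\xi|-\langle X_0,\xi\rangle ,\qquad 0\le p(\xi)\le2\|\xi\|_{L^1}.
\]
Let $m$ be the infimum of $p(\alpha+du)$ over $u\in C_c^\infty(\BH^3)$. The linear functional $t\alpha+du\mapsto tm$ is well defined, because $m=0$ if $\alpha$ has the form $du$ on $U_n$. It is at most $p$: for $t>0$ by the definition of $m$, and for $t\le0$ because $m$ and $p$ are nonnegative.

By the Hahn--Banach theorem it extends to a functional $\xi\mapsto\int\langle Y,\xi\rangle$ which is at most $p$, with $Y\in L^\infty(U_n)$. This inequality says that $|X_0+Y|\le1$. Extend $Y$ by zero. It annihilates every $du$, so it is divergence free on $\BH^3$. Thus $X_n=X_0+Y$ is a calibration, and it equals $X_0$ near $\Lambda$. Choosing $u_n$ nearly minimizing, we get
\begin{equation}\label{small}
\int_{U_n}|\alpha+du_n|-\langle X_n,\alpha+du_n\rangle=p(\alpha+du_n)-m<1/n .
\end{equation}
This proves (1).

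Outside $C$, the function $\rho$ is locally $C^{1,1}$, with $|\nabla\rho|=1$. Comparison with the distance to a support plane gives $\Delta\rho\ge2\tanh\rho$. Let $\chi=\chi(\rho)$ be smooth and nondecreasing, equal to $0$ for $\rho\le3/2$ and to $1$ for $\rho\ge2$. Integrating by parts on $W$,
\begin{align*}
\int\chi|du_n|&\ge-\int\chi\langle\nabla\rho,\nabla|u_n|\rangle=\int|u_n|(\chi\Delta\rho+\chi'),\\
-\int\chi\langle X_n,du_n\rangle&=\int u_n\chi'\langle X_n,\nabla\rho\rangle\ge-\int|u_n|\chi' .
\end{align*}
Adding these and using \eqref{small}, we find $\int_{W\cap\{\rho>2\}}|u_n|<1/n$. For a test function $0\le\zeta\le1$ supported in $W\cap\{\rho>2\}$, it follows that
\[
\int\zeta|du_n|\le\frac1n-\int u_n\langle X_n,\nabla\zeta\rangle\longrightarrow0 .\qedhere
\]
\end{proof}

A first application recovers Anderson's solution together with a calibration.

\begin{lem}\label{start}
There is a calibrated lamination $\Lambda_0$ separating $O^+$ from $O^-$.
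\end{lem}

\begin{proof}
Take $\Lambda=\emptyset$ and $\alpha=df$ in Lemma~\ref{duality}, where $f=1$ on $O^+\cap\{\rho>1\}$ and $f=0$ on $O^-\cap\{\rho>1\}$. Pass to a subsequence with $X_n\to X$ weak-$*$. By \eqref{coarea} and a diagonal argument, there is $t\in(0,1)$ such that along a further subsequence $e_{X_n}(\{f+u_n>t\})\to0$ on compact sets. Lemma~\ref{sets} gives a limit $E$ of zero excess, which agrees with $O^+$ where $\rho>2$. The components of $\partial E$ are complete and lie in $\{\rho\le2\}$, so they are $X$--leaves. Put $\Lambda_0=\partial E$.
\end{proof}

The following lemma is the main step.

\begin{lem}\label{extend}
Let $W$ be a gap of a calibrated lamination $\Lambda$. If $H_1(W;\BR)\ne0$, then $\Lambda$ is contained in a strictly larger calibrated lamination.
\end{lem}

\begin{proof}
Choose a smooth closed $1$--form $\alpha$ on $W$ with integral $1$ along some loop. Each of $O^\pm$ is simply connected, and is contained in $W$ or disjoint from it. So after subtracting an exact form we may assume that $\alpha=0$ where $\rho>1$. Take $X_n$ and $u_n$ from Lemma~\ref{duality}, with $X_n\to X$ weak-$*$. By \eqref{excess}, $X$ calibrates $\Lambda$. We find an $X$--leaf in $W$ in two steps.

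\medskip
\noindent\textbf{Step 1}\quad The universal cover $\widetilde W$ contains a set $E$ with $e_X(E)=0$, whose boundary is nonempty and lies over $\{\rho\le2\}$.

Let $v_n$ be a primitive of $\alpha+du_n$ on $\widetilde W$. There is a deck transformation $\tau$ with $v_n\circ\tau=v_n+1$ for all $n$. Fix a small ball $B_0\subset\widetilde W$, and add a constant to $v_n$ so that $0$ is a median of $v_n$ on $B_0$. For $0<t<1$, the set $E_n^t=\{v_n>t\}$ fills at most half of $B_0$ and at least half of $\tau B_0$.

By Lemma~\ref{duality}(1) and \eqref{coarea}, $\int_0^1e_{X_n}(E_n^t)(K)\,dt\to0$ for each compact $K\subset\widetilde W$. If $K$ lies over $\{\rho>2\}$, then by Lemma~\ref{duality}(2) the same holds with perimeter in place of excess. By a diagonal argument we can fix one $t$ and a subsequence along which all these excesses and perimeters tend to zero. The limit $E$ given by Lemma~\ref{sets} is neither empty nor all of $\widetilde W$, and has no boundary over $\{\rho>2\}$.

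\medskip
\noindent\textbf{Step 2}\quad The smooth surface $\partial E$ is complete.

Otherwise it contains a divergent path $c$ of finite length. The projection of $c$ converges to a point $q\in\BH^3$. As $\partial E$ is a closed submanifold of $\widetilde W$, we have $q\in\Lambda$. In a lamination chart at $q$, the tail of the projected path stays in one complementary component, which is therefore bounded on one side by the plaque $P$ through $q$. So for a small ball $B$ about $q$, one half $B'$ of $B\setminus P$ lies in $W$ and contains a tail of the path. Lift $B'$ to $\widetilde W$ along $c$, and regard $F=E\cap B'$ as a subset of $B$. We may assume that the normal of $P$ points into $B'$. In the other case, replace $X$ by $-X$ and $E$ by its complement for the rest of this step.

We claim that $e_X(F)=0$ in all of $B$. Let $\zeta\in C_c^\infty(B)$ be nonnegative. Cutting off with functions of the distance to $P$, we find $\zeta_j\in C_c^\infty(B')$ which increase to $\zeta$ on $B'$ and have $\int|\nabla\zeta_j|$ bounded. By \eqref{excess}, $\int_{B'}\zeta|D\one_F|<\infty$. Hence $F$ has locally finite perimeter in $B$. The traces of $\one_F$ and $\one_{B'\setminus F}$ on $P$ from the side of $B'$ add up to $1$. So, as measures restricted to $P$,
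\[
|D\one_F|+|D\one_{B'\setminus F}|=|D\one_{B'}| .
\]
Since $\dv(vX)$ is linear in $v$, we get $e_X(F)+e_X(B'\setminus F)=e_X(B')=0$ on $P$. Both terms are nonnegative, and the claim follows.

Thus $\partial F$ is a smooth minimal surface in $B$. It passes through $q$ and lies on one side of $P$. By the maximum principle it coincides with $P$ near $q$. This is impossible, since it contains the tail of the path.

\medskip
Now a component of $\partial E$ covers an $X$--leaf $L\subset W$, and $\Lambda\cup\overline L$ is the required lamination.
\end{proof}

\begin{thm}\label{maximal}
There is a calibrated lamination $\Lambda\subset C$ which separates $O^+$ from $O^-$, and all of whose gaps $W$ have $H_1(W;\BR)=0$.
\end{thm}

\begin{proof}
Order the calibrated laminations containing $\Lambda_0$ by inclusion, respecting orientations. Along a chain, the sets of their calibrations are nested, nonempty and weak-$*$ compact. So one calibration serves for the whole chain, and the closure of the union is an upper bound. Zorn's lemma gives a maximal element, and Lemma~\ref{extend} finishes the proof.
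\end{proof}

\section{Planes in a maximal lamination}\label{sec4}

We first find one plane. The decomposition of a gap used here is modeled on that of Dippolito \cite{Di}.

\begin{lem}\label{oneplane}
The lamination $\Lambda$ of Theorem~\ref{maximal} has a leaf which is a plane.
\end{lem}

\begin{proof}
Let $W$ be the gap containing $O^+$, and let $\widehat W$ be its completion in the path metric. Lamination charts show that $\widehat W$ is a manifold with boundary. Since the leaves are two sided, each component of $\partial\widehat W$ is a copy of a leaf.

Fix a small $h_1<h_0$. On each fiber of $\Pi$ below height $h_0$, take the point of $\Lambda$ furthest toward $\Omega^+$. By Lemma~\ref{collar} and the disjointness of leaves, these points form one annular sheet. The part of $\widehat W$ inside this sheet with $h\le h_1$ is a product $D\times(0,h_1]$, where $D$ is a closed disk at height $h_1$. Remove $D\times(0,h_1)$ and call the result $M$. Then $H_1(M;\BR)=0$. The components of $\partial M$ are leaves, except that one has had an annular end replaced by $D$.

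\medskip
\noindent\textbf{Step 1}\quad Outside a compact set, $M$ is a product of a surface and an interval.

Choose a $C^1$ vector field near $\Lambda$ which is positively transverse to the leaves. By Lemma~\ref{collar}(3), we can take it to be defined and tangent to the fibers of $\Pi$ throughout the region \eqref{thin} for $h\le h_1$. A \emph{short arc} is an integral arc of length less than $1$, with interior in $W$ and endpoints on $\Lambda$. By transversality, the short arcs form an open subset $F\times[0,1]$ of $\widehat W$.

The set $W$ misses $O^-$, so it misses the region outside the outermost sheet. Hence for small $h_1$ the short arcs cover $M\cap\{h<h_1\}$. Also, $W\cap\{h\ge h_1\}$ is bounded. Cover the compact set $\Lambda\cap\{h\ge h_1\}$ by finitely many small lamination charts whose vertical segments are integral arcs. In each chart, every component of the intersection with $W$ is a union of short arcs, except possibly the top and bottom ones. The exceptions are relatively compact in $\widehat W$. So the short arcs cover $M$ outside a compact set.

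Take a proper smooth function $\lambda\ge0$ on $M$ and a large regular value $\lambda_0$ of its restriction to $F$. Let $F_0$ be the set of initial points of short arcs in $M$ at which $\lambda\ge\lambda_0$, with its compact components discarded. This is a surface with compact boundary, and the closure $K_0$ of $M\setminus(F_0\times[0,1])$ is a compact $3$--manifold containing $D$. As $M$ is connected, each component of $F_0$ has nonempty boundary.

\medskip
\noindent\textbf{Step 2}\quad Some component of $\partial\widehat W$ is a plane.

Exhaust each component of $F_0$ by compact connected subsurfaces containing a neighborhood of its boundary, with no relatively compact complementary components. Adding their products with $[0,1]$ to $K_0$ gives an exhaustion $K_0\subset K_1\subset\cdots$ of $M$. The closure of $M\setminus K_j$ is $F_j\times[0,1]$, where $F_j$ has no compact component. By excision, $H_2(M,K_j)=H_2(F_j,\partial F_j)=0$. So $H_1(K_j;\BR)=0$. The first Betti number of a compact orientable $3$--manifold is at least the total genus of its boundary. Hence $\partial K_j$ consists of spheres.

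If $F_0$ is empty, the component of $\partial M$ containing $D$ is a sphere, and the corresponding leaf is a plane.

Otherwise $\partial K_j$ is the union of $K_j\cap\partial M$ and the nonempty family of annuli $\partial F_j\times[0,1]$. Removing a nonempty finite family of disjoint annuli from a sphere leaves at least two disks. So some component $P_j$ of $K_j\cap\partial M$ is a disk not containing $D$. By construction $P_j$ contains a component of $K_0\cap\partial M$. There are finitely many of these, so one of them lies in infinitely many $P_j$. Those disks are nested and exhaust a component of $\partial M$. This component does not contain $D$, so it is a leaf, and it is a plane.
\end{proof}

To pass from one plane to many, we use holonomy. Let $I$ be a short open arc transverse to a calibrated lamination $\Lambda$. Write $L_x$ for the leaf through $x$. A loop $a$ in $L_y$ based at $y\in I$ can be pushed transversally to a path $a_x$ in $L_x$, for $x\in\Lambda\cap I$ near $y$. This path runs from $x$ to a point of $\Lambda\cap I$ which we call $a(x)$. The map $x\mapsto a(x)$ is an increasing local homeomorphism of $\Lambda\cap I$. We need two facts.

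\begin{itemize}
\item[(H1)] If $a$ is essential, $x$ is close enough to $y$, and $a(x)=x$, then $a_x$ is essential in $L_x$. Indeed, the exponential maps of $L_x$ at $x$ converge to that of $L_y$ at $y$. So the lift of $a_x$ to $\BR^2$ converges to the lift of $a$, which is not closed. Applying this to a commutator, we see that if $a,b$ do not commute in $\pi_1(L_y)$ and both fix $x$, then $a_x,b_x$ do not commute in $\pi_1(L_x)$.
\item[(H2)] Let $Z$ be a closed union of leaves. For a residual set of $y\in Z\cap I$, every loop at $y$ fixes a neighborhood of $y$ in $Z\cap I$ pointwise \cite{EMT}. Indeed, countably many holonomy maps represent all the germs, and the frontier of the fixed set of each is nowhere dense.
\end{itemize}

A leaf meets $I$ in a countable set. So if $Z\cap I$ is nonempty and has no isolated points, the residual set in (H2) meets uncountably many leaves.

\begin{lem}\label{many}
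Suppose that $\Gamma$ bounds no properly embedded area minimizing plane. If a leaf $\Sigma$ of a calibrated lamination is a plane, then uncountably many leaves of $\overline\Sigma$ are planes.
\end{lem}

\begin{proof}
Put $\Lambda=\overline\Sigma$, and assume that only countably many of its leaves are planes. The leaves are noncompact, so their fundamental groups are free. Call a leaf \emph{small} if it is a plane or an annulus, and \emph{big} otherwise. Thus a leaf is big exactly when its group is nonabelian. Call $L$ \emph{recurrent} if some point of $L\cap I$ is not isolated in $L\cap I$, for some transversal $I$. By holonomy, this then holds at every point and for every transversal. A leaf which is not recurrent is open in its closure. We reach a contradiction in four steps.

\medskip
\noindent\textbf{Step 1}\quad No small leaf is recurrent.

Suppose $L$ is small and recurrent. Then $\overline L\cap I$ has no isolated points. By (H2) and our assumption, there are $y\in\overline L\cap I$ and an essential loop at $y$ which fixes $\overline L\cap I$ pointwise near $y$. By (H1), infinitely many plaques of $L$ in one chart carry base points of essential loops in $L$ of bounded length. These base points leave every compact subset of $L$.

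This is impossible if $L$ is a plane. If $L$ is an annulus, it contains a closed geodesic, as its injectivity radius is bounded below and its curvature is at most $-1$. Let $\ell$ be the length of this geodesic. An essential loop staying at distance at least $s$ from it has length at least $\ell\cosh s$. This is again a contradiction.

\medskip
\noindent\textbf{Step 2}\quad There is a big leaf.

Every leaf meets the compact set $C\cap\{h=h_0/2\}$. So $\Lambda$ contains a minimal nonempty closed union of leaves. Let $L$ be one of its leaves. If $L$ is recurrent, it is big by Step~1. If not, $\overline L\setminus L$ is a closed union of leaves, and so it is empty. Then $L$ is properly embedded. By Lemma~\ref{collar}(4) it is a closed surface with one puncture. It is not a plane, by hypothesis, so it is big.

\medskip
Let $Z$ be the closure of the union of the big leaves. By Step~1, $\Sigma$ is open in $\Lambda$, so it misses $Z$. Fix a transversal $I$ meeting $Z$, and put $T=\Lambda\cap I$.

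\medskip
\noindent\textbf{Step 3}\quad There are $y\in Z\cap I$ and two noncommuting loops $a,b$ at $y$ which fix $Z\cap I$ pointwise near $y$.

If $Z\cap I$ has an isolated point $y$, then $L_y$ is big, and any two noncommuting loops will do. Otherwise, (H1), (H2) and our assumption give a nonempty open subset of $Z\cap I$ on which some loop pushes to closed essential loops. Choose $y$ in this subset with $L_y$ big, and let $a$ be the resulting loop at $y$. In a nonabelian free group, centralizers of nontrivial elements are cyclic, and no nontrivial cyclic subgroup is normal. So some conjugate $b$ of $a$ does not commute with $a$. Like $a$, it fixes $Z\cap I$ pointwise near $y$.

\medskip
\noindent\textbf{Step 4}\quad There is a big leaf outside $Z$.

By Step~3 and (H1), on some interval $J$ about $y$ the maps $a^{\pm1},b^{\pm1}$ are defined, and their common fixed points are exactly the points of $Z\cap J$. At each of these points the two pushed loops do not commute. Choose $x_0\in\Sigma\cap J$, say with $x_0>y$, so close to $y$ that the four maps send $T\cap[y,x_0]$ into $J$. Let $q$ be the largest point of $Z\cap[y,x_0]$. Then $q<x_0$, and there is no common fixed point in $(q,x_0]$.

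Let $g(x)$ and $G(x)$ be the least and the greatest of the four points $a^{\pm1}(x),b^{\pm1}(x)$. These are continuous functions, and $q<g(x)<x<G(x)$ for $x\in T\cap(q,x_0]$. Hence the iterates $g^n(x)$ decrease to $q$. Moreover, $x<g(x_0)$ implies $G(x)<x_0$. So, by iterating $G$, every leaf which meets $(q,x_0]$ meets the compact interval $[g(x_0),x_0]$.

By Zorn's lemma, let $Q$ be minimal among the closed unions of leaves which meet $[g(x_0),x_0]$. Any leaf of $Q$ which meets $(q,x_0]$ is then dense in $Q$. It is small, since it does not lie in $Z$, and so it is not recurrent. Therefore all points of $Q\cap(q,x_0]$ are isolated. This set is thus a sequence $z_1>z_2>\cdots$ converging to $q$.

An increasing local homeomorphism fixing $q$ acts on the tail of this sequence by a shift of the index. So, regarding $a$ and $b$ as loops at $q$, both $[a,b]$ and $a[a,b]a^{-1}$ fix $z_n$ for large $n$. These two elements do not commute, because $a$ and $b$ freely generate a free group. By (H1), $L_{z_n}$ is big for large $n$. But $z_n\notin Z$. This contradiction proves the lemma.
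\end{proof}

Every leaf of a calibrated lamination is complete, embedded and area minimizing, and has asymptotic boundary $\Gamma$. So Lemmas~\ref{oneplane} and~\ref{many} give parts (1) and (2) of the Main theorem.

\begin{thm}\label{dichotomy}
Every $C^2$ Jordan curve in $\Si$ bounds a properly embedded area minimizing plane, or else it bounds uncountably many pairwise disjoint complete embedded area minimizing planes.
\end{thm}

\begin{rmk}
By Lemma~\ref{collar}, each of these planes deformation retracts onto its intersection with the compact convex set $C\cap\{h\ge h_0/2\}$. For a nonproper plane, this intersection is connected and intrinsically noncompact. So convex sets do not cut these planes into compact disks, as they do proper ones.
\end{rmk}

\section{Curves with no proper solution}\label{sec5}

It remains to find an open dense set of curves for which the second alternative holds. We force a handle by attaching a small slit annulus to the curve. Related constructions appear in \cite{A2,MW}.

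\begin{defn}
A \emph{filling} of $\Gamma\in A$ is a locally perimeter minimizing set $E\subset\BH^3$ which contains $O^+$ and misses $O^-$. Let $A'$ be the set of $\Gamma\in A$ such that, for every filling $E$, some loop in $E$ has nonzero linking number with some loop in $\BH^3\setminus\overline E$.
\end{defn}

The definition of $A'$ is symmetric in the two sides of $\Gamma$, and is invariant under M\"obius transformations.

\begin{lem}\label{open}
The set $A'$ is open in the $C^0$ topology, and no curve in $A'$ bounds a properly embedded area minimizing plane.
\end{lem}

\begin{proof}
Let $\Gamma_n\to\Gamma\in A'$ uniformly, and let $E_n$ be a filling of $\Gamma_n$. A closed disk in $\Omega^\pm$ lies on the corresponding side of $\Gamma_n$ for large $n$. So a subsequence of $E_n$ converges to a filling $E$ of $\Gamma$. By Theorem~\ref{regularity}, a linked pair of loops for $E$ serves for $E_n$ when $n$ is large. This proves openness.

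A properly embedded area minimizing plane with asymptotic boundary $\Gamma$ lies in $C$ by the maximum principle. By Lemma~\ref{collar}(4) it separates $O^+$ from $O^-$, so it bounds a filling $E$. The Mayer--Vietoris sequence gives $H_1(E)=0$, and hence $\Gamma\notin A'$.
\end{proof}

\begin{lem}\label{dense}
The set $A'$ is dense in $A$ in the $C^0$ topology.
\end{lem}

\begin{proof}
Identify $\BR^2$ with $\mathbb C$. Let $R=\{1<|z|<1+\delta\}$, and let $S$ be the shell $\{1\le|(z,h)|\le1+\delta\}$ in $\BH^3$. Fix $\delta<1/2$ so small that $S$ has volume less than $c_0$ in each unit ball centered on the vertical axis.

Given $\Gamma\in A$, choose a point of $\Omega^-$ very near $\Gamma$. Center a tiny copy of $R$ there, with its negative real axis pointing to the nearest point of $\Gamma$. Cut a narrow slit out of the copy along the positive real axis, join the copy to $\Omega^+$ by a narrow strip along the negative real axis, and round the corners. The boundary of the resulting domain is a curve in $A$ uniformly close to $\Gamma$.

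Now let the size of the copy, and the relative widths of the slit and the strip, tend to zero. Rescale so that the copy is $R$. We obtain Jordan domains $\Omega_n$ which converge to $R$ away from the real axis, in the sense that compact subsets of $R\setminus\BR$ eventually lie in $\Omega_n$, and compact subsets of $\mathbb C\setminus(\overline R\cup\BR)$ eventually miss $\overline\Omega_n$. Also $\overline\Omega_n$ misses the segment $[0,3]$ and the disks of radius $1/2$ about its endpoints. We claim that $\partial\Omega_n\in A'$ for large $n$.

If not, there are fillings $E_n$ with no linked pair of loops, converging to a minimizing set $E$. The surface $\partial E$ lies in the convex hull of $\partial R\cup\BR\cup\{\infty\}$. Near a point of $\BR\setminus\partial R$, the proof of Lemma~\ref{collar}(2) and (3) applies, since it is local. It shows that $\partial E$ has at most one sheet there. The two sides of the axis both lie in $E$ or both lie outside $E$, so there is no sheet.

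Thus $\PI(\partial E)\subset\partial R\cup\{\infty\}$, and by the maximum principle $\partial E$ lies in the cylinder $|z|\le1+\delta$. The hyperbolic width of this cylinder tends to zero as $h\to\infty$. By Theorem~\ref{schoen}, $h$ is bounded on $\partial E$. Therefore $\partial E$ lies in the convex hull of $\partial R$. It follows that $E\subset S$, and that $E$ contains the half ball over every disk in $R$. In particular $E$ contains the circle
\[
\gamma=\{|z|=1+\delta/2,\ h=\delta/4\}.
\]
By the choice of $\delta$ and Theorem~\ref{regularity}, $\overline E$ misses the vertical axis.

Let $\gamma_n$ be the boundary of the vertical rectangle $[0,3]\times[\epsilon_n,3]$ over the real axis. For large $n$, we have $\gamma\subset E_n$, and the part of $\gamma_n$ with $h\ge1/4$ misses $\overline E_n$. If $\epsilon_n$ is small enough, the rest of $\gamma_n$ lies in half balls over disks missing $\overline\Omega_n$, so it too misses $\overline E_n$. The circle $\gamma$ crosses the rectangle exactly once. So the two loops are linked, which is a contradiction.
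\end{proof}

Lemmas~\ref{open} and~\ref{dense} give part (3), and the Main theorem is proved.

\section{Final remarks}\label{sec6}

\subsection{The method}

Placing new minimizers in the gaps left by old ones is the idea behind Bangert's secondary laminations of the torus \cite{Ba}. Cutting until no homology remains is the idea behind Gabai's sutured manifold hierarchies \cite{Ga1}. Laminations determined by a calibration were studied by Bangert and Cui \cite{BC}. The point of Lemma~\ref{extend} is that the calibration can be changed inside any gap, however complicated, so the process can be run to the end. In Lemma~\ref{many}, Step~1 is close to an argument in \cite{ADMV}, and the set $Q$ of Step~4 is a local minimal set in the sense of Cantwell and Conlon \cite{CC}.

\subsection{Closed hyperbolic manifolds}

The same arguments apply when there is no boundary at infinity.

\begin{thm}
Let $N$ be a closed oriented hyperbolic $3$--manifold with $b_1(N)>0$. Then $N$ has a continuous foliation by smooth minimal surfaces, or it contains uncountably many pairwise disjoint complete embedded planes whose lifts to $\BH^3$ are area minimizing.
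\end{thm}

\begin{proof}
Define calibrations and leaves on $N$ as before, omitting every condition that involves $C$ or $\rho$. Lemma~\ref{surfaces} applies to their lifts. The proofs of Lemma~\ref{duality}(1) and Lemma~\ref{extend} are unchanged. Starting from the empty lamination, we get a maximal calibrated lamination $\Lambda$, which is nonempty because $b_1(N)>0$.

If $\Lambda\ne N$, apply the proof of Lemma~\ref{oneplane} to any gap, with $M=\widehat W$ and no disk $D$. The case $F_0=\emptyset$ cannot occur, since no leaf is a sphere. So some leaf is a plane. In the proof of Lemma~\ref{many}, a properly embedded leaf is now a closed surface of genus at least two, and hence is big. The facts about free groups used there also hold in these surface groups: centralizers of nontrivial elements are cyclic, no nontrivial cyclic subgroup is normal, and two noncommuting elements generate a free group. So uncountably many leaves are planes.
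\end{proof}

\subsection{Open problems}

We used the smoothness of $\Gamma$ to make the convex hull thin near infinity. Does every Jordan curve, or at least every quasicircle, bound a complete embedded area minimizing plane?

The planes we construct may accumulate on themselves. We do not know whether a smooth Jordan curve can bound a nonproper area minimizing plane which is also homeomorphic onto its image.

\begin{thebibliography}{ADMV}

\bibitem[ADMV]{ADMV} F. Alcalde Cuesta, F. Dal'Bo, M. Mart\'inez, A. Verjovsky, \emph{Minimality of the horocycle flow on laminations by hyperbolic surfaces with non-trivial topology}, Discrete Contin. Dyn. Syst. 36 (2016).

\bibitem[A1]{A1} M. Anderson, \emph{Complete minimal varieties in hyperbolic space}, Invent. Math. 69 (1982).

\bibitem[A2]{A2} M. Anderson, \emph{Complete minimal hypersurfaces in hyperbolic $n$--manifolds}, Comment. Math. Helv. 58 (1983).

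\bibitem[An]{An} G. Anzellotti, \emph{Pairings between measures and bounded functions and compensated compactness}, Ann. Mat. Pura Appl. 135 (1983).

\bibitem[Ba]{Ba} V. Bangert, \emph{On minimal laminations of the torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989).

\bibitem[BC]{BC} V. Bangert, X. Cui, \emph{Calibrations and laminations}, Math. Proc. Cambridge Philos. Soc. 162 (2017).

\bibitem[CC]{CC} J. Cantwell, L. Conlon, \emph{Poincar\'e--Bendixson theory for leaves of codimension one}, Trans. Amer. Math. Soc. 265 (1981).

\bibitem[CM1]{CM1} T. Colding, W. Minicozzi, \emph{The space of embedded minimal surfaces of fixed genus in a $3$--manifold IV; locally simply connected}, Ann. of Math. 160 (2004).

\bibitem[CM2]{CM2} T. Colding, W. Minicozzi, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. 167 (2008).

\bibitem[Co1]{Co1} B. Coskunuzer, \emph{Generic uniqueness of least area planes in hyperbolic space}, Geom. Topol. 10 (2006), 401--412.

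\bibitem[Co2]{Co2} B. Coskunuzer, \emph{Least area planes in hyperbolic $3$--space are properly embedded}, Indiana Univ. Math. J. 58 (2009).

\bibitem[Co3]{Co3} B. Coskunuzer, \emph{On the number of solutions to the asymptotic Plateau problem}, J. G\"okova Geom. Topol. 5 (2011).

\bibitem[Co4]{Co4} B. Coskunuzer, \emph{Non-properly embedded minimal planes in hyperbolic $3$--space}, Commun. Contemp. Math. 13 (2011).

\bibitem[CMT]{CMT} B. Coskunuzer, W. Meeks, G. Tinaglia, \emph{Non-properly embedded $H$--planes in $\mathbb H^3$}, J. Differential Geom. 105 (2017).

\bibitem[Di]{Di} P. Dippolito, \emph{Codimension one foliations of closed manifolds}, Ann. of Math. 107 (1978).

\bibitem[EMT]{EMT} D. Epstein, K. Millett, D. Tischler, \emph{Leaves without holonomy}, J. London Math. Soc. 16 (1977).

\bibitem[Fe]{Fe} H. Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. 24 (1974).

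\bibitem[Ga1]{Ga1} D. Gabai, \emph{Foliations and the topology of $3$--manifolds}, J. Differential Geom. 18 (1983).

\bibitem[Ga2]{Ga2} D. Gabai, \emph{On the geometric and topological rigidity of hyperbolic $3$--manifolds}, J. Amer. Math. Soc. 10 (1997).

\bibitem[Gi]{Gi} E. Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.

\bibitem[HLS]{HLS} Z. Huang, B. Lowe, A. Seppi, \emph{Uniqueness and non-uniqueness for the asymptotic Plateau problem in hyperbolic space}, arXiv:2309.00599.

\bibitem[MW]{MW} F. Mart\'in, B. White, \emph{Properly embedded, area-minimizing surfaces in hyperbolic $3$--space}, J. Differential Geom. 97 (2014).

\bibitem[Om]{Om} H. Omori, \emph{Isometric immersions of Riemannian manifolds}, J. Math. Soc. Japan 19 (1967).

\bibitem[Sc]{Sc} R. Schoen, \emph{Estimates for stable minimal surfaces in three dimensional manifolds}, in: Seminar on minimal submanifolds, Ann. of Math. Stud. 103, 1983.

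\bibitem[Si]{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem[So]{So} T. Soma, \emph{Existence of least area planes in hyperbolic $3$--space with co-compact metric}, Topology 43 (2004).

\end{thebibliography}

\end{document}
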